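\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\overline{\mathbb{D}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\pt}{\mathbin{\widehat\otimes}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Weak amenability of uniform algebras]{Beads, derivations and weak amenability of uniform algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a polynomially convex compact set $X\subset\C^2$ such that $P(X)$ is weakly amenable and $P(X)\ne C(X)$. This gives a negative answer to the question whether Sheinberg's theorem on amenable uniform algebras extends to weakly amenable ones. For the algebras $R(K)$ of plane compact sets we prove the opposite: $R(K)$ is weakly amenable only if $R(K)=C(K)$. Both proofs exchange a measure for another one with the same local masses and control the error by a Marcinkiewicz sum.
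\end{abstract}

\maketitle

\section{Introduction}

This paper answers two questions about derivations of uniform algebras.

\subsection{Derivations of $R(K)$}

Let $A$ be a commutative Banach algebra. A {\it derivation} of $A$ into a Banach $A$-bimodule $M$ is a linear map $D\colon A\to M$ with
$$
D(fg)=f\cdot Dg+Df\cdot g.
$$
Following Bade, Curtis and Dales \cite{BCD}, one calls $A$ {\it weakly amenable} if every bounded derivation into a symmetric bimodule (one with $f\cdot x=x\cdot f$) is zero. A uniform algebra on a compact space $X$ is {\it trivial} if it equals $C(X)$.

Trivial uniform algebras are amenable, and therefore weakly amenable. Sheinberg \cite{Sh} proved that every amenable uniform algebra is trivial. Whether weak amenability is enough for this conclusion is a long-standing question; see \cite{F} and the survey \cite{FH}. It has been studied in particular for $R(K)$, the uniform closure on a compact set $K\subset\C$ of the rational functions with poles off $K$.

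The obvious obstructions to weak amenability can all be absent in a non-trivial algebra. Wermer \cite{W} found a non-trivial $R(K)$ without non-zero bounded point derivations, McKissick \cite{Mc} a normal one, and Izzo \cite{I} a strongly regular one. Cole \cite{C} constructed a non-trivial uniform algebra whose maximal ideal space consists of peak points. Morris conjectured that $R(K)$ is weakly amenable as soon as it has no non-zero bounded point derivations. Feinstein \cite{F} disproved this with a specially designed set $K$, and Heath \cite{H} made the example regular. Our first theorem shows that every $K$ with $R(K)\ne C(K)$ carries a derivation.

We write $|F|$ for the area of $F$. Integrals with no measure indicated are taken with respect to area, and
$$
\widehat\nu(z)=\int\frac{d\nu(\zeta)}{\zeta-z}.
$$

\begin{theorem}\label{plane}
Let $\nu$ be a finite complex measure on a compact set $K\subset\C$ which annihilates $R(K)$, and let $t>0$. There is a Borel set $F\subset K$ with $|K\setminus F|\le C\|\nu\|/t$ such that
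\begin{equation}\label{L2}
\int_F|f'\,\widehat\nu|^2\le Ct\,\|\nu\|\,\max_K|f|^2
\end{equation}
for all rational functions $f$ with poles off $K$. The constant $C$ is absolute.
\end{theorem}

\begin{corollary}\label{RK}
$R(K)$ is weakly amenable if and only if $R(K)=C(K)$.
\end{corollary}

\begin{proof}
Suppose that $R(K)\ne C(K)$, and take an annihilating measure $\nu\ne0$. The function $\widehat\nu$ vanishes off $K$. It does not vanish almost everywhere, because $\db\widehat\nu=-\pi\nu$. So for large $t$ it is non-zero on a subset of $F$ of positive area. By \eqref{L2}, the map $f\mapsto f'\widehat\nu$ extends to a bounded derivation of $R(K)$ into the symmetric bimodule $L^2(F)$. Its value at $f(z)=z$ is not zero.
\end{proof}

\subsection{A non-trivial weakly amenable uniform algebra}

For general uniform algebras the answer is different. Let $A\pt A$ be the projective tensor square of $A$, which is again a commutative Banach algebra. Put
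$$
\diag(f\otimes g)=fg,\qquad [f]=f\otimes1-1\otimes f .
$$
For a compact set $X\subset\C^2$, the uniform closure of the polynomials on $X$ is denoted by $P(X)$. A uniform algebra on $X$ is {\it normal} if for any two disjoint closed subsets of $X$ it contains a function equal to $0$ on the first and to $1$ on the second. Here is our main result.

\begin{theorem}\label{main}
There is a polynomially convex compact set $X\subset\C^2$ such that $A=P(X)$ has the following properties:

(a) $A\ne C(X)$;

(b) there are $m_n\in A\pt A$ with $\diag m_n=1$ and $\|[f]\,m_n\|\to0$ for every polynomial $f$;

(c) $A$ is normal, and every point of $X$ is a peak point for $A$.
\end{theorem}

\begin{corollary}\label{wa}
This non-trivial uniform algebra is weakly amenable. Moreover, every bounded derivation of $A$ into a unital Banach bimodule is, on polynomials, a pointwise limit of inner derivations.
\end{corollary}

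\begin{proof}
Let $D\colon A\to M$ be such a derivation. The formula $T(a\otimes b)=Da\cdot b$ defines a bounded operator $T\colon A\pt A\to M$, and
$$
T([f]\,m)=Df\cdot\diag m+f\cdot Tm-Tm\cdot f .
$$
With $x_n=Tm_n$ we obtain $Df=\lim(x_n\cdot f-f\cdot x_n)$ for all polynomials $f$. If $M$ is symmetric, this gives $D=0$. A derivation into a symmetric bimodule $M$ that is not unital takes its values in the unital submodule $1\cdot M$, so it vanishes too.
\end{proof}

{\bf Remarks.}
1. Two is the least possible number of generators. A singly generated uniform algebra has the form $R(K)$ with $\C\setminus K$ connected, and Corollary \ref{RK} applies to it.
\smallskip

2. The sequence $m_n$ cannot be bounded. Otherwise $A$ would be amenable \cite{J}, and hence trivial by Sheinberg's theorem.
\smallskip

3. The algebra is obtained by adjoining algebraic functions to $R(K)$ for a Swiss cheese $K$. This operation is due to Cole \cite{C}, as are the averaging argument for (a) and the use of roots to produce peak points. Basener \cite{Ba} gave a finitely generated example in which all points are peak points. The new ingredient is a choice of holes in $K$ that yields (b).
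\smallskip

Our method has a parallel in the work of Eiderman, Reznikov and Volberg \cite[Section~2]{ERV} on the analytic capacity of a union of small separated sets, or beads. They exchange each bead for a model of the same mass, so that the two Cauchy transforms agree to first order at infinity. The errors add up to a Marcinkiewicz sum, and the places where this sum is large are discarded by Chebyshev's inequality. We make a similar exchange in both directions. For Theorem \ref{plane} we pass from beads to a bounded density; here the exchange takes the form of the classical Calder\'on--Zygmund decomposition \cite{St}, and the point is that the discarded set does not depend on $f$. For Theorem \ref{main} we solve a smooth version of the problem and then pass from densities to beads.

Section \ref{smooth} proves Theorem \ref{plane}. In Section \ref{alg} we reduce Theorem \ref{main} to a statement about rational functions, the Main Lemma. Section \ref{ex} shows by an explicit example that Theorem \ref{plane} breaks down on coverings. The Main Lemma is proved in Section \ref{ml}, and Section \ref{q} states a question that we leave open.

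\section{Derivatives of rational functions:\\ smoothing the beads}\label{smooth}

\begin{proof}[Proof of Theorem \ref{plane}]
Let $\sigma=|\nu|$. Denote by $Q_j$ the maximal half-open dyadic squares with $\sigma(Q_j)>t|Q_j|$, by $c_j$ their centers and by $\ell_j$ their side lengths. Then
$$
\sigma(Q_j)\le4t|Q_j|,\qquad \sum_j|Q_j|\le\|\nu\|/t .
$$
The restriction of $\sigma$ to $G=\C\setminus\bigcup Q_j$ gives mass at most $t|Q|$ to every dyadic square $Q$. So it has a density bounded by $t$.

Let $D_j$ be the open disc with center $c_j$ and radius $2\ell_j$. Outside $\bigcup D_j$ define the Marcinkiewicz function
$$
g(z)=\sum_j\frac{\ell_j\,\sigma(Q_j)}{|z-c_j|^3}.
$$
Termwise integration shows that the integral of $g$ over $\C\setminus\bigcup D_j$ is at most $\pi\|\nu\|$. Let $F$ consist of those $z\in K\setminus\bigcup D_j$ for which $g(z)\le t$ and $\int|\zeta-z|^{-1}d\sigma(\zeta)<\infty$. The last condition holds almost everywhere, so
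\begin{equation}\label{cheb}
|K\setminus F|\le5\pi\|\nu\|/t,\qquad \int_Fg^2\le\pi t\|\nu\|.
\end{equation}

Let $f$ be rational with $|f|\le1$ on $K$. We exchange the measure $f\nu$ for a function $b_f$. On $G$ let $b_f$ be the density of $f\nu$, and on $Q_j$ let it be the constant $|Q_j|^{-1}\int_{Q_j}f\,d\nu$. Then $|b_f|\le4t$ and $\|b_f\|_1\le\|\nu\|$, whence $\|b_f\|_2^2\le4t\|\nu\|$.

For $\delta>0$ put
$$
u_\delta(z)=\frac{\bar z}{|z|^2+\delta^2},\qquad
\kappa_\delta(z)=-\partial u_\delta(z)=\frac{\bar z^2}{(|z|^2+\delta^2)^2}.
$$
The function $\db u_\delta$ is positive with integral $\pi$, and its Fourier transform has the same modulus as that of $\kappa_\delta$. Therefore $\|\kappa_\delta*b_f\|_2\le\pi\|b_f\|_2$.

The difference between $f\nu$ and the measure with density $b_f$ vanishes on $G$. On $Q_j$ it has mass zero and variation at most $2\sigma(Q_j)$. Since $|\nabla\kappa_\delta(z)|\le C|z|^{-3}$, it follows that
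$$
|\kappa_\delta*(f\nu)-\kappa_\delta*b_f|\le Cg\quad\text{on }F.
$$
Together with \eqref{cheb} this gives, uniformly in $\delta$,
\begin{equation}\label{trunc}
\int_F|\kappa_\delta*(f\nu)|^2\le Ct\|\nu\|.
\end{equation}

Now fix $z\in F$. The function
$$
\zeta\mapsto\frac{f(\zeta)-f(z)-f'(z)(\zeta-z)}{(\zeta-z)^2}
$$
is rational with poles off $K$, so $\nu$ annihilates it. By dominated convergence,
$$
f'(z)\widehat\nu(z)=\int\frac{f(\zeta)-f(z)}{(\zeta-z)^2}\,d\nu(\zeta)
=\lim_{\delta\to0}\big(\kappa_\delta*(f\nu)-f\cdot(\kappa_\delta*\nu)\big)(z).
$$
Fatou's lemma and \eqref{trunc}, applied to $f$ and to the constant $1$, yield \eqref{L2}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{alg}

Let $\DD$ be the closed unit disc, and write $\jb{k}=(1+|k|^2)^{1/2}$.

\begin{lemma}[Main Lemma]\label{ML}
Let $0<\e<1$. There are a set $L$, obtained by deleting from $\DD$ finitely many open discs whose radii sum to less than $\e$, and rational functions $H_1,k_1,\dots,H_N,k_N$ with poles off $L$, such that on $L$
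\begin{equation}\label{MLeq}
\Big|\sum_iH_ik_i'-1\Big|\le\frac12,\qquad \sum_i\jb{k_i}\,|H_i|^{1/2}\le\e .
\end{equation}
\end{lemma}

In this section we derive the theorem from this lemma.

\subsection{The algebra}

McKissick's theorem \cite{Mc} (see also \cite{K}) says that one can delete from $\DD$ a sequence of open discs, with arbitrarily small sum of radii, so that $R(K_0)$ is normal on the remaining set $K_0$. Then $R(K)$ is normal for every compact $K\subset K_0$.

Apply the Main Lemma with $\e=\e_n=2^{-n-3}$, $n\ge1$. Let $\Bbbk\subset\C$ be a countable algebraically closed field containing the coefficients of all the resulting rational functions. Note that $\Bbbk$ is dense in $\C$. Define $K$ by deleting from $\DD$ three families of open discs, each with sum of radii at most $1/8$:
\begin{itemize}
\item the discs given by the Main Lemma for all $\e_n$;
\item McKissick's discs;
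\item one disc centered at each point of $\Bbbk$.
\end{itemize}
The set $K$ has positive area. No non-zero element of the field $\Bbbk(z)$ has a zero or a pole on $K$.

Let $\F$ be an algebraic closure of $\Bbbk(z)$; it is a countable field. Let $X$ be the set of all unital $\Bbbk$-algebra homomorphisms $x\colon\F\to\C$ with $x(z)\in K$, in the topology of pointwise convergence. We regard $f\in\F$ as the function $x\mapsto x(f)$ on $X$.

Let $p_f(z,y)\in\Bbbk(z)[y]$ be the monic minimal polynomial of $f$. Evaluation at $\zeta\in K$ is a field embedding $\Bbbk(z)\to\C$. By the extension theorem for field embeddings,
\begin{equation}\label{roots}
\{f(x):x\in X,\ z(x)=\zeta\}=\{y\in\C:p_f(\zeta,y)=0\}.
\end{equation}
These roots are simple, since the discriminant of $p_f$ is a non-zero element of $\Bbbk(z)$. They are bounded uniformly in $\zeta\in K$. Thus $X$ is a closed subset of a countable product of closed discs, so it is compact and metrizable.

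Let $A$ be the closure of $\F$ in $C(X)$. As $\Bbbk$ is dense in $\C$, this is a uniform algebra, and it contains $\chi(z)$ for every $\chi\in R(K)$. In particular, every character of $A$ sends $z$ into $K$, so its restriction to $\F$ is a point of $X$. Hence $X$ is the maximal ideal space of $A$.

\subsection{Non-triviality}

We claim that $\bar z\notin A$. Otherwise $|f-\bar z|<1/2$ on $X$ for some $f\in\F$. The arithmetic mean $r$ of the roots of $p_f$ belongs to $\Bbbk(z)$, and $|r-\bar z|<1/2$ on $K$ by \eqref{roots}. By compactness this inequality persists on a set $K'$, free of poles of $r$, obtained from $\DD$ by deleting only finitely many of our discs. The area of $K'$ is at least $3\pi/4$, and its boundary has length at most $3\pi$. Green's formula gives the contradiction
$$
\frac{3\pi}2\le2|K'|=\Big|\int_{\partial K'}(\bar z-r)\,dz\Big|<\frac{3\pi}2 .
$$

\subsection{Tensors concentrated near the diagonal}

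\begin{lemma}\label{tens}
For every $f\in\F$ and $\delta>0$ there is $m\in A\pt A$ with
\begin{equation}\label{good}
\diag m=1,\qquad \|[z]\,m\|+\|[f]\,m\|<\delta .
\end{equation}
\end{lemma}

\begin{proof}
For $a_i,b_i\in A$, the finite sum $\sum a_i\otimes b_i$ is the average of the tensors $(\sum\sigma_ia_i)\otimes(\sum\sigma_ib_i)$ over all signs $\sigma_i=\pm1$. Consequently
\begin{equation}\label{signs}
\Big\|\sum a_i\otimes b_i\Big\|_{A\pt A}\le\max_X\sum|a_i|\cdot\max_X\sum|b_i| .
\end{equation}

Take the functions $H_i,k_i\in\Bbbk(z)$ corresponding to $\e_n$. Put $\tau=\sum H_ik_i'$ and choose $s_i\in\F$ with $s_i^2=H_i$. The divided difference $(k_i(z)-k_i(\zeta))/(z-\zeta)$ is a finite sum of products of an element of $\Bbbk(z)$ and an element of $\Bbbk(\zeta)$. So it defines a tensor $q_i$ with $[z]\,q_i=[k_i]$ and $\diag q_i=k_i'$. Set
$$
\mu_n=(\tau^{-1}\otimes1)\sum_i(s_i\otimes s_i)\,q_i .
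$$
Then $\diag\mu_n=1$ and
$$
[z]\,\mu_n=(\tau^{-1}\otimes1)\sum_i(s_ik_i\otimes s_i-s_i\otimes s_ik_i).
$$
By \eqref{MLeq} and \eqref{signs}, $\|[z]\,\mu_n\|\le4\e_n^2$.

To include $f$, clear the denominators in $p_f$. This gives $p\in\Bbbk[z,y]$ with $p(z,f)=0$ and $\partial_yp(z,f)\ne0$ in $\F$. Write
$$
p(z_1,y_1)-p(z_2,y_2)=(z_1-z_2)P_1+(y_1-y_2)P_2
$$
with polynomials $P_1,P_2$. Substitute $z\otimes1$, $f\otimes1$, $1\otimes z$, $1\otimes f$ for $z_1,y_1,z_2,y_2$. The resulting tensors satisfy $[f]P_2=-[z]P_1$ and $\diag P_2=\partial_yp(z,f)$. After multiplication by $\partial_yp(z,f)^{-1}\otimes1$ we have tensors $e,e_1$, independent of $n$, with $\diag e=1$ and $[f]\,e=[z]\,e_1$. For large $n$ the tensor $m=e\mu_n$ satisfies \eqref{good}.
\end{proof}

\subsection{Two generators}

\begin{lemma}\label{gen}
For every $f\in\F$ the set $\{w\in\F:f\in\Bbbk[z,w]\}$ is dense in $A$.
\end{lemma}

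\begin{proof}
It suffices to approximate a given $v\in\F$. By the primitive element theorem, $u=v+cf$ generates $\Bbbk(z)(v,f)$ over $\Bbbk(z)$ for all but finitely many $c\in\Bbbk$. Fix a small such $c$. Choose a non-zero $q\in\Bbbk[z]$ such that $qf\in\Bbbk[z,u]$ and $qu$ is integral over $\Bbbk[z]$. Put $w=u+c_1q^{-2}$, where $c_1\in\Bbbk$ is non-zero and so small that $w$ is still close to $v$.

The element $c_1/q=qw-qu$ is integral over $\Bbbk[z,w]$. So $1/q$ satisfies a monic equation, of degree $d$ say, over this ring. Multiplying the equation by $q^{d-1}$, we see that $1/q\in\Bbbk[z,w]$. Then $u$ and $f$ lie in $\Bbbk[z,w]$ as well.
\end{proof}

For $f\in\F$ and $n\ge1$, let $U_{f,n}$ be the set of $w\in A$ such that $\|f-P(z,w)\|<1/n$ for some polynomial $P$. Let $V_n$ be the set of $w\in A$ for which some $m$ with $\diag m=1$ satisfies $\|[z]\,m\|+\|[w]\,m\|<1/n$. These countably many sets are open, and they are dense by Lemmas \ref{gen} and \ref{tens}. By Baire's theorem they have a common element $w$.

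The functions $z,w$ generate $A$, and $X$ is the maximal ideal space of $A$. Hence $(z,w)$ maps $X$ homeomorphically onto a polynomially convex subset of $\C^2$, and under this identification $A=P(X)$ \cite[Chapter~III]{G}. Since $w\in\bigcap V_n$, there are $m_n$ with $\diag m_n=1$, $[z]\,m_n\to0$ and $[w]\,m_n\to0$. The identity $[fg]=(f\otimes1)[g]+(1\otimes g)[f]$ extends this to all polynomials. Thus (a) and (b) are proved.

\subsection{Normality and peak points}

Let $U$ be a neighborhood of $x\in X$, and let $\zeta=z(x)$. Any finitely many elements of $\F$ are polynomials over $\Bbbk(z)$ in a single element. So $U$ contains a set
$$
\{|z-\zeta|<\delta,\ |f-f(x)|<\delta\},\qquad f\in\F .
$$
Near $\zeta$ the roots of $p_f$ are holomorphic functions $\phi_1,\dots,\phi_d$ with distinct values, where $\phi_1(\zeta)=f(x)$. Take $\chi\in R(K)$ with $\chi(\zeta)=1$ that vanishes outside a small disc centered at $\zeta$, and put
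$$
g=\chi(z)\prod_{j=2}^d\big(f-\phi_j(z)\big).
$$
Approximating the $\phi_j$ by Taylor polynomials, we see that $g\in A$. Also $g(x)\ne0$, and $g=0$ off $U$ if the disc is small enough. Thus $A$ is regular on its maximal ideal space, and by Shilov's theorem it is normal.

Normalize $g$ by $g(x)=1$, and take $n$ with $\|g\|+1\le2^n$. Since $\F$ is dense and algebraically closed, there is $u\in\F$ with $\|u^n-g\|<8^{-n}$. The function $u/u(x)$ equals $1$ at $x$, has norm at most $4$, and has modulus at most $1/4$ off $U$. By Bishop's criterion \cite[Section~II.11]{G}, the existence of such a function for every $U$ makes $x$ a peak point. This proves (c).\qed

\section{An example}\label{ex}

Let $L$ be obtained from $\DD$ by deleting finitely many open discs with sum of radii less than $1/2$. Apply Theorem \ref{plane} to the measure $dz$ on $\partial L$. We get a set $F\subset L$ with $|F|\ge1$ on which $\int_F|f'|^2\le C\max_L|f|^2$, with an absolute constant. One might expect this to remain true on coverings of $L$, at least when the number of sheets is bounded. The next example, which is not used in the proofs, shows that it does not.

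\begin{example}
For every $\e>0$ there are such a set $L$ with sum of radii less than $\e$, an eight-sheeted unbranched covering of a neighborhood of $L$, and holomorphic functions $u,v$ on the covering, such that $u'v-uv'=1$ and $|u|,|v|\le\e$ over $L$. In particular, $|u'|+|v'|\ge1/\e$ at every point over $L$.
\end{example}

\begin{proof}
Let $\wp$ be the Weierstrass function with $(\wp')^2=4\wp^3+4$, and let $Z$ be the set of its zeros and poles. The zeros are simple. Over $\C\setminus Z$ adjoin three square roots:
$$
a^2=\wp,\qquad g^2=\tfrac12\wp'+a^3,\qquad u^2=g/a .
$$
No radicand vanishes, because $(\frac12\wp'+a^3)(\frac12\wp'-a^3)=1$. From $\wp''=6\wp^2$ we get $g'/g=\frac32a$. So for $v=u/g$ we have $u'v-uv'=uv\,g'/g=\frac32$. Moreover $|g|^{\pm2}\le1+2|\wp|^{3/2}$, and therefore
$$
|u|^2,\ |v|^2\le|\wp|^{-1/2}+2|\wp|^{1/4}\le C\dist(z,Z)^{-1/2}.
$$
Replace $u(z)$ by $(3n/2)^{-1/2}u(nz)$, and likewise for $v$. Delete the discs of radius $n^{-7/3}$ centered at the $O(n^2)$ points of $Z/n$ in $\{|z|\le2\}$. Then the sum of the radii is $O(n^{-1/3})$, and so are $|u|^2$ and $|v|^2$ over $L$.
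\end{proof}

\section{Proof of the Main Lemma}\label{ml}

We first find smooth functions $h_i$ that can play the role of the $H_i$ and have small $\db$-derivatives. Call $(h,k)$ a {\it smooth pair} if $k$ is rational, $h\in C_c^\infty(\C)$, and $\supp h$ contains no pole of $k$. Products with a factor $h$ or $\db h$ are understood to vanish off $\supp h$. The {\it cost} of the pair is
$$
\operatorname{cost}(h,k)=\int\jb{k}^2\,|\db h| .
$$

\subsection{One smooth pair}

\begin{lemma}\label{one}
For every $\eta>0$ there is a smooth pair with $\int hk'=1$ and $\operatorname{cost}(h,k)<\eta$.
\end{lemma}

\begin{proof}
We consider pairs $(g,k)$ of rational functions with the following properties. Both have only simple poles and vanish at infinity. Every pole of $k$ is a zero of $g$ of order at least two. The residues $m_j$ of $g$ at its poles $a_j$ add up to $1$. For such a pair put
$$
S_0=\sum_j|m_j|,\qquad S_2=\sum_j|m_j||k(a_j)|^2,\qquad J=-\sum_jm_jk'(a_j)\,\bar a_j .
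$$
The function $gk'=\sum_jm_jk'(a_j)/(z-a_j)$ is $O(|z|^{-3})$ at infinity. Since $\int_{|z|<R}(z-a)^{-1}=-\pi\bar a$ for $R>|a|$, we have $\int gk'=\pi J$.

Fix $\theta>0$. For small $\rho>0$, split each pole of $g$ into three:
$$
\widetilde g=g\prod_j\frac{(z-a_j)^3}{(z-a_j)^3-\rho^3},\qquad
\widetilde k=k+\theta\sum_j\frac{\rho}{z-a_j}.
$$
The new pair has the same three properties, because each $a_j$ has become a double zero of $\widetilde g$. The poles of $\widetilde g$ are the points $a_j+\rho\omega$ with $\omega^3=1$. Write $g=m_j/(z-a_j)+b_j+O(z-a_j)$ near $a_j$. As $\rho\to0$, the residue of $\widetilde g$ and the values of $\widetilde k$, $\widetilde k'$ at $a_j+\rho\omega$ are
\begin{gather*}
\widetilde m_{j,\omega}=\tfrac13(m_j+b_j\rho\omega)+O(\rho^2),\\
\widetilde k=k(a_j)+\theta\bar\omega+O(\rho),\qquad
\widetilde k'=k'(a_j)-\theta\omega/\rho+O(\rho).
\end{gather*}
Since $\sum\omega=\sum\omega^2=0$, we have $\sum_\omega\widetilde m_{j,\omega}\,\omega=O(\rho^2)$. It follows that
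$$
\widetilde S_0=S_0+O(\rho),\qquad \widetilde S_2=S_2+\theta^2S_0+O(\rho),
$$
and
$$
\widetilde J=J+\frac\theta\rho\sum_{j,\omega}\widetilde m_{j,\omega}\,\omega\,(\bar a_j+\rho\bar\omega)+O(\rho)=J+\theta+O(\rho).
$$
So the gain in $J$ is linear in $\theta$, while the growth of $S_2$ is quadratic.

Start with $g=1/z$, $k=0$, and perform $n$ splittings with $\theta=n^{-1/2}$, taking $\rho$ small enough each time. We arrive at a pair with $S_0+S_2\le3$ and $|J|\ge\sqrt n/2$.

It remains to cut $g$ off. Let $0\le\chi\le1$ be a smooth function that vanishes within distance $\delta$ of the poles of $g$ and $k$, and for $|z|\ge2/\delta$. We take $\chi=1$ at the points of $\{|z|\le1/\delta\}$ whose distance from the poles is at least $2\delta$. We may require $|\nabla\chi|\le2/\delta$ on the small annuli and $|\nabla\chi|\le2\delta$ on the large one.

Let $\delta\to0$. Then $\int\chi gk'\to\pi J$. In the cost of $(\chi g,k)$, the annuli around the points $a_j$ contribute at most $C(S_0+S_2)+o(1)$, and the large annulus at most $C+o(1)$, with $C$ absolute. The annuli around the poles of $k$ contribute $o(1)$, because $\jb{k}^2|g|$ is bounded there. Hence $h=\chi g/\int\chi gk'$ has the required properties if $n$ is large and $\delta$ is small.
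\end{proof}

\subsection{Spreading the pair over the disc}

\begin{lemma}\label{many}
For every $\eta>0$ there is a finite family of smooth pairs $(h_i,k_i)$ such that
\begin{equation}\label{part}
\sum_ih_ik_i'=1\quad\text{on }\{|z|\le2\},
\end{equation}
and
\begin{equation}\label{small}
\sum_i\operatorname{cost}(h_i,k_i)<\eta,\qquad \sup_\C\sum_i\jb{k_i}|h_i|^{1/2}<\eta .
\end{equation}
\end{lemma}

\begin{proof}
Take a pair $(h,k)$ from Lemma \ref{one} with cost less than $\eta/36$. Let $\Lambda$ be the square lattice of mesh $b$. The $\Lambda$-periodic function
$$
T(z)=b^2\sum_{\lambda\in\Lambda}(hk')(z-\lambda)
$$
is a Riemann sum, so $T\to1$ and $\nabla T\to0$ uniformly as $b\to0$. Fix $b$ so small that the cost of $(h/T,k)$ is still less than $\eta/36$. For $t>0$ and $\lambda\in\Lambda$ with $|\lambda|\le3/t$, put
$$
h_\lambda(z)=tb^2\,(h/T)(z/t-\lambda),\qquad k_\lambda(z)=k(z/t-\lambda).
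$$

Let $t$ be small. Then \eqref{part} holds by the definition of $T$. There are at most $36(tb)^{-2}$ pairs, and the cost of each is $(tb)^2$ times that of $(h/T,k)$. This gives the first inequality in \eqref{small}. The overlap of the supports of the $h_\lambda$ is bounded independently of $t$. Hence $\sum\jb{k_\lambda}|h_\lambda|^{1/2}=O(t^{1/2})$, which gives the second.
\end{proof}

\subsection{From densities to beads}

Fix the family of Lemma \ref{many} with $\eta=\e^3/22$. First delete from $\DD$ discs centered at the poles of the $k_i$, with sum of radii less than $\e/2$. All $k_i$ and $k_i'$ are bounded on the remaining set $L_0$.

Divide the plane into squares $Q$ of side $s$ with centers $z_Q$. From now on $s\to0$, and the constants in $O(\cdot)$ may depend on everything chosen so far. In the formula
$$
h_i(z)=\frac1\pi\int\frac{\db h_i(\zeta)}{z-\zeta}
$$
we will replace the density on $Q$ by point masses whose sum is
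$$
c_i=c_i(Q)=\pi^{-1}s^2\,\db h_i(z_Q).
$$
This differs from $\pi^{-1}\int_Q\db h_i$ by $O(s^3)$. The poles created in this way must almost cancel in $\sum H_ik_i'$. At the same time, because of the square roots in \eqref{MLeq}, only a few of the $H_i$ may share a pole. We therefore make the cancellation take place in pairs.

Suppose that $|z_Q|<2$, and put $a_i=c_ik_i'(z_Q)$. Applying $\db$ to \eqref{part} gives $\sum a_i=0$. If $a_i\ne0$, set
$$
c_{il}=\frac{c_i}{a_i}\cdot\frac{a_i|a_l|-a_l|a_i|}{\sum_j|a_j|}.
$$
If $a_i=0$, or if $|z_Q|\ge2$, set $c_{ii}=c_i$ and $c_{il}=0$ for $l\ne i$. In all cases
\begin{equation}\label{split}
\sum_lc_{il}=c_i,\qquad \sum_l|c_{il}|\le2|c_i| .
\end{equation}
For $|z_Q|<2$ the matrix $\big(c_{il}k_i'(z_Q)\big)$ is antisymmetric.

To each unordered pair $\{i,l\}$, including those with $i=l$, assign its own point $p$ in the interior of $Q$. Use the same pattern in all squares, so that distinct points are at least $\kappa s$ apart, with $\kappa>0$ independent of $s$. Put $c_i(p)=c_{il}$, $c_l(p)=c_{li}$, and $c_j(p)=0$ for all other $j$. Then at most two of the numbers $c_j(p)$ are non-zero, and
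\begin{equation}\label{cancel}
\sum_jc_j(p)\,k_j'(z_Q)=0\qquad (p\in Q,\ |z_Q|<2).
\end{equation}
Here and below, terms with $c_j(p)=0$ are omitted. Define
$$
H_i(z)=\sum_p\frac{c_i(p)}{z-p},\qquad
r(p)=\frac{16}{\e^2}\sum_i|c_i(p)|\,\jb{k_i(z_Q)}^2\quad(p\in Q).
$$
Let $L$ be $L_0$ minus the open discs with centers $p$ and radii $r(p)$; only finitely many of them are non-empty. By \eqref{split}, \eqref{small} and the convergence of Riemann sums,
$$
\limsup_{s\to0}\sum_pr(p)\le\frac{32\,\eta}{\pi\e^2}<\frac\e2 .
$$
So for small $s$ the radii of all the deleted discs sum to less than $\e$.

Fix $z\in L$. Let $p$ be the nearest of our points, and let $Q$ be its square. Then $|z-z_Q|\le3s$, and in particular $|z_Q|<2$. We claim that, uniformly in $z$,
\begin{equation}\label{appr}
H_i(z)=h_i(z)+\frac{c_i(p)}{z-p}+O\Big(s\log\frac1s\Big).
\end{equation}
Indeed, the squares $Q'$ with $|z-z_{Q'}|\le3s$ contribute $O(s)$ to $h_i(z)$. Their points other than $p$ lie at distance at least $\kappa s/2$ from $z$, so they contribute $O(s)$ to $H_i(z)$. In each of the remaining squares the two measures have variation $O(s^2)$, and their masses agree up to $O(s^3)$. Since only a bounded region is involved, their Cauchy transforms at $z$ differ by $O(s^3|z-z_{Q'}|^{-2})$. The Marcinkiewicz sum of these errors is $O(s\log(1/s))$, which proves \eqref{appr}.

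If $c_i(p)\ne0$, then $z_Q\in\supp h_i$. Hence the values of $k_i$ and $k_i'$ at $z$ differ from those at $z_Q$ by $O(s)$. Also, since $|z-p|\ge r(p)$,
\begin{equation}\label{peak}
\frac{|c_i(p)|}{|z-p|}\,\jb{k_i(z_Q)}^2\le\frac{\e^2}{16}.
\end{equation}
Combining \eqref{part}, \eqref{cancel}, \eqref{appr} and \eqref{peak}, we get
$$
\sum_iH_i(z)k_i'(z)=1+\sum_i\frac{c_i(p)}{z-p}\big(k_i'(z)-k_i'(z_Q)\big)+o(1)=1+o(1).
$$
Finally, at most two of the $c_i(p)$ are non-zero, so \eqref{small}, \eqref{appr} and \eqref{peak} give
$$
\sum_i\jb{k_i(z)}\,|H_i(z)|^{1/2}\le\eta+2\cdot\frac\e4+o(1).
$$
Both estimates are uniform on $L$. Thus \eqref{MLeq} holds for small $s$. The Main Lemma is proved, and with it Theorem \ref{main}.\qed

\section{Question on approximate amenability}\label{q}

Ghahramani and Loy \cite{GL} call a Banach algebra {\it approximately amenable} if every bounded derivation into a dual bimodule is a pointwise limit of a net of inner derivations. Corollary \ref{wa} gives such an approximation only on the polynomials. The tensors $m_n$ are unbounded, so the convergence need not pass to the whole algebra. Is there a non-trivial approximately amenable uniform algebra? By Corollary \ref{RK} it could not be of the form $R(K)$. We do not know the answer in general.

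\end{document}
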